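# STATIONARY POINTS IN FIXED DIMENSION UNDER QUANTUM QUERIES

Claude

*Autonomous unpublished manuscript*

We study how many quantum queries are needed to find an $\varepsilon$-stationary point of a smooth nonconvex function of $d$ variables, with $d$ fixed. On the unit cube the answer is shown to be $\varepsilon^{-2d/(d+7)}$, up to logarithmic factors, for every $d\ge16$. The upper bound comes from a multistage procedure that runs a quantum walk on a sublevel set and narrows the possible remaining decrease at each stage. In every dimension $d\ge2$ it uses polynomially fewer queries than any classical algorithm. On the whole space the situation is different: for $d\ge16$, quantum algorithms need order $\varepsilon^{-2}$ queries, so gradient descent is optimal up to a constant factor.

*AMS subject classifications.* 68Q12, 90C26, 90C60.

*Key words and phrases.* Adversary method, effective resistance, multistage procedure, quantum walk, query complexity, stationary point.

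**1. Introduction.** The cost of finding an approximately stationary point of a smooth function is a basic question in nonconvex optimization [see, e.g., Vavasis (1993), Carmon et al. (2020), Bubeck and Mikulincer (2024) and Hollender and Zampetakis (2025)]. Gradient descent needs $O(\varepsilon^{-2})$ evaluations. When the dimension may grow with $1/\varepsilon$, this cannot be improved, even by a quantum algorithm [Zhang and Li (2023)]. In fixed dimension, the classical question has recently been answered in nearly all cases by Ou, Paudice and Wang (2026) and Zhou, Liu and Suzuki (2026). To our knowledge, the quantum question has remained open.

Consider, for example, a function on the unit cube. An optimal randomized algorithm in dimension $d\ge6$ samples a coarse grid, explores the connected region lying below the best sampled value, and finishes by descent. It makes order $\varepsilon^{-2d/(d+4)}$ queries. Grover search speeds up the sampling and lowers the exponent to $2d/(d+6)$. One might expect this to be optimal, since following a path is an inherently sequential task.

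However, the explored region has more structure than a path. It may contain many cells, but descent crosses it in comparatively few. A quantum walk can exploit the difference.

The aim of this paper is to determine how much can be gained. We obtain (i) an algorithm on the cube with exponent $2d/(d+7)$, (ii) a matching lower bound for $d\ge16$, and (iii) the lower bound $\Omega(\varepsilon^{-2})$ on $\mathbb R^d$ for $d\ge16$.

The closest earlier work is that of Ou, Paudice and Wang (2026). Their algorithm, which refines the warm start of Aldous (1983), supplies the outline of ours, and their lower bounds also hide one hard instance inside another. Our search routine belongs to the electrical network framework of Belovs (2013), Piddock (2019) and Apers, Gilyén and Jeffery (2021). In addition to finding a marked vertex, it must control which vertex is found. Resampling the tail of a hidden path, with one coordinate serving as a clock, comes from the local search bounds of Aaronson (2006) and Zhang (2009). The feature of our hard functions that produces the number $7$ is a bundle of independently wandering corridors, only one of which continues.

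The paper proceeds as follows. Section 2 fixes the model and reviews the classical results. Section 3 presents and analyzes the multistage procedure. Section 4 establishes the lower bounds, and Section 5 discusses what remains open. Three technical lemmas are proved in the Appendix.

**2. The classical problem.** Let the domain $\mathcal X$ be $[0,1]^d$ or $\mathbb R^d$, and let $f$ have a $1$-Lipschitz gradient on $\mathcal X$. On $\mathbb R^d$ assume also that $f(0)-\inf f\le1$. A point $x\in\mathcal X$ is *$\varepsilon$-stationary* if
$$\langle\nabla f(x),x'-x\rangle\ge-\varepsilon|x'-x|\qquad\text{for all }x'\in\mathcal X.$$
At an interior point this says that $|\nabla f(x)|\le\varepsilon$.

Throughout, $d$ is fixed and $\varepsilon$ is small. The symbols $\lesssim$, $\asymp$ and $O$ hide constants depending on $d$, and $\tilde O$ also hides powers of $\log(1/\varepsilon)$. The following result is quoted only for comparison.

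PROPOSITION 1 [Bubeck and Mikulincer (2024), Ou, Paudice and Wang (2026)]. *Up to logarithmic factors, the randomized query complexity on $[0,1]^d$ is $\varepsilon^{-p_d}$, where $p_d=2d/(5+\sqrt{4d+1})$ for $2\le d\le5$ and $p_d=2d/(d+4)$ for $d\ge6$.*

*Quantum queries.* A query is the unitary $|x\rangle|a\rangle\mapsto|x\rangle|a\oplus\mathrm{ans}(x)\rangle$. Here $\mathrm{ans}(x)$ encodes $f(x)$ and $\nabla f(x)$, and the algorithm may choose any finite precision for points and answers. Only queries are counted. Let $Q^{\rm cube}(\varepsilon)$ and $Q^{\rm space}(\varepsilon)$ be the least numbers of queries that give an $\varepsilon$-stationary point with probability at least $2/3$ on every input.

*Electrical networks.* For a finite graph with conductances $c(v,v')$, put $\deg v=\sum_{v'}c(v,v')$ and $\mathcal E(u)=\sum_{\{v,v'\}}c(v,v')(u(v)-u(v'))^2$. The resistance from a vertex $x$ to a set $A$ is defined by
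$$1/R(x,A)=\min\{\mathcal E(u):u(x)=1,\ u|_A=0\},$$
with $R(x,A)=0$ for $x\in A$. We shall use the inequality
$$R(x,A)\le R(x,B)+\max_{v\in B}R(v,A).\tag{1}$$
To prove it, call the maximum $b$. We may assume that the graph is connected and that $b<R=R(x,A)<\infty$. Let $G$ be the Green function grounded at $A$, and let $u=G(x,\cdot)$. Then $u(x)=R$, and $u(v)\le G(v,v)\le b$ on $B$. Hence $(u-b)_+$ vanishes on $B$, equals $R-b$ at $x$, and has energy at most $\mathcal E(u,(u-b)_+)=R-b$. This gives $R(x,B)\ge R-b$.

**3. The multistage procedure.** We first pass to a lattice. Let $n$ be the least power of two with $n\ge2\sqrt d/\varepsilon$. The function $n^2f(\cdot/n)$ has a $1$-Lipschitz gradient on $[0,n]^d$. Let $g$ denote its values at integer points, as reported by the oracle with error at most $1/4$.

If $p/n$ is not $\varepsilon$-stationary, the rescaled function has slope below $-2$ in some feasible coordinate direction at $p$. The corresponding lattice neighbor $p'$ then has $g(p')\le g(p)-1$. By *descent* we mean moving repeatedly to such a neighbor. Whenever descent finds none, the whole procedure stops and returns $p/n$, which is a correct answer.

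For $h$ a power of two, an *$h$-cell* is a closed cube of side $h$ in the dyadic partition of $[0,n]^d$. Its value $V(C)$ is the least value of $g$ at its corners. Averaging the smoothness inequality over a random corner with mean $p$ gives
$$V(C)\le g(p)+dh^2\qquad\text{for every lattice point }p\in C.\tag{2}$$
Let $H$ be the least power of two with $H^{d+7}\ge n^d$, and put $c_h=(h/H)^d$. We use the scales $h=H,2H,\dots,h_*$, where $h_*$ is the first with $c_h\ge H$.

Given a threshold $\mu$, call an $h$-cell *low* if its value is less than $\mu$. The network $G_h$ has one vertex for each low $h$-cell, and low cells that touch are joined with conductance $c_h$. In addition, each of the $c_h$ many $H$-cells inside a low $h$-cell is attached to it as a *leaf*, with conductance $1$. (When $h=H$, the leaf is a separate copy of the cell.) We search these networks with the following routine.

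LEMMA 3.1. *Consider a network with conductances at least $1$, no isolated vertex, and $\sum_v\deg v\le W/8$. Suppose that $O(1)$ queries determine the edges at a vertex and whether it belongs to a set $A$. Given $x\notin A$ and $r\ge1$, with $W,r\le n^{O(1)}$, there is a quantum routine using $\tilde O(\sqrt{Wr})$ queries that either returns a vertex of $A$ or fails, such that:*

(a) *if $R(x,A)\le r$, it fails with probability at most $1/n$;*

(b) *for every $B\subset A$, it returns a vertex of $B$ with probability at most $O(r\log^2n)/R(x,B)+1/n$.*

Fix $0<\kappa\le1/2$ and a large constant $C_1$, and set
$$\Lambda=\lceil(\log n)^{5/\kappa}\rceil,\qquad t_i=H^2\Lambda^i,\qquad r_i=C_1(H/c_h)\Lambda^{(1+\kappa)i}.$$
Let $I=I(h)$ be the least index with $t_I\ge3dh^2$. For a leaf $x$ of $G_h$, let $A_i(x)$ be the set of leaves of value at most $V(x)-t_i$. An *$i$-search* runs Lemma 3.1 with $A=A_i(x)$, $r=r_i$ and $W=C_1H^3$, and replaces $x$ by the leaf returned, if there is one.

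- Step 1. For each scale $h$, sample $H^4\lceil\log n\rceil$ corners of the $h$-grid uniformly. Find the least value $\mu$ among all the samples by the algorithm of Dürr and Høyer (1996).
- Step 2. Descend for $2dH^2+1$ steps from the best sample. Let $x$ be an $H$-cell containing the last point.
- Step 3. For $h=H,2H,\dots,h_*/2$, perform one $I$-search in $G_h$. At the first failure, keep that $h$ and go to Step 4. If there is no failure, take $h=h_*$ and explore classically the component of low cells containing $x$. Replace $x$ by a leaf at the lowest corner of that component, if this lowers $V(x)$.
- Step 4. For $i=I-1,\dots,0$, repeat $i$-searches in $G_h$ until one fails. Abort if $\Lambda$ of them succeed for the same $i$.
- Step 5. Descend for $(d+1)H^2$ steps from the lowest corner of $x$.

THEOREM 1. *For $d\ge3$,*
$$Q^{\rm cube}(\varepsilon)=\tilde O\big(\varepsilon^{-2d/(d+7)}\big).$$
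*For $d=2$ and every $\delta>0$, $Q^{\rm cube}(\varepsilon)=O_\delta(\varepsilon^{-4/9-\delta})$. Only function values are used.*

REMARK. The exponent can be read off as follows. The $H$-grid has about $H^7$ cells. With about $H^2$ queries, Step 1 leaves $H^3$ of them. A descent of $H^2$ steps crosses only about $H$ cells, so the quantum walk costs $\sqrt{H^3\cdot H}=H^2$. Since $2d/(d+7)<p_d$, Proposition 1 shows that the speedup is polynomial for every $d\ge2$.

3.1. *Proof of Theorem 1.* Minimum finding among $M$ items costs $O(\sqrt M\log n)$ queries with error $1/n$, so Step 1 costs $\tilde O(H^2)$. At each scale, the sample misses the lowest fraction $H^{-4}$ of the corners with probability at most $1/n$. With probability $1-o(1)$, therefore, there are $O(H^3/c_h)$ low $h$-cells for every $h$. On this event $W=C_1H^3$ is admissible in Lemma 3.1, and the exploration in Step 3 costs $O(H^2)$. We abort if it costs more.

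The procedure maintains
$$V(x)<\mu-dh^2.\tag{3}$$
This holds after Step 2 by (2). A success in Step 3 lowers $V(x)$ by at least $3dh^2$, which gives (3) at scale $2h$. Later moves only lower $V(x)$. By (2) and (3), $x$ is always a leaf of the current network.

Call $x$ *$i$-trapped* if $R(x,A_i(x))>r_i$. There are $\tilde O(1)$ searches in all, so with probability $1-o(1)$ an $i$-search fails only at an $i$-trapped leaf.

Step 3 ends at an $I$-trapped leaf. This is immediate if it ends with a failure. If it ends with the exploration, (2) shows that all leaves of the component have value at least $V(x)-dh^2$, and so $R(x,A_I(x))=\infty$.

Next suppose that the $(i-1)$-searches of Step 4 start at an $i$-trapped leaf $x_0$. Put $A=A_i(x_0)$, and follow the quantity
$$Z=\min\{R(x,A),r_i\}$$
as $x$ moves. It starts at $r_i$, and it is zero after $\Lambda$ successes. For $u>0$, inequality (1) shows that the set $\{v:R(v,A)\le Z-u\}$ has resistance at least $u$ from the current leaf. By Lemma 3.1(b), the positive part of the decrease of $Z$ in one search has conditional expectation at most
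$$\int_0^{r_i}\min\Big\{1,\frac{O(r_{i-1}\log^2n)}u\Big\}\,du+\frac{r_i}n=O(r_{i-1}\log^3n).$$
By Markov's inequality, $\Lambda$ successes have probability $O(\Lambda^{-\kappa}\log^3n)=O(\log^{-2}n)$. Since $I=O(\log n)$, Step 4 ends at a $0$-trapped leaf with probability $1-o(1)$.

Suppose that descent from this leaf survives all $(d+1)H^2$ steps. By (2) and (3), every $h$-cell containing a point of its path is low. By (2), an $H$-cell containing its endpoint belongs to $A_0(x)$. Points fewer than $h$ steps apart lie in equal or touching $h$-cells. Since $c_h\le2^dH$, we obtain
$$R(x,A_0(x))\le2+O(1+H^2/h)/c_h\le C_1H/c_h=r_0,$$
a contradiction. Thus Step 5 returns a stationary point.

It remains to count queries. Each search costs $\tilde O(\sqrt{H^3r_I})$. Since $\Lambda^I\lesssim\Lambda c_h^{2/d}$,
$$r_I=\tilde O\big(Hc_h^{2(1+\kappa)/d-1}\big).$$
For $d\ge3$ take $\kappa=1/2$. Then $r_I=\tilde O(H)$ and the total is $\tilde O(H^2)$. For $d=2$ the total is $\tilde O(H^{2+\kappa/2})$, with $\kappa$ arbitrarily small. Finally, $H^2\asymp\varepsilon^{-2d/(d+7)}$. □

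**4. Lower bounds.** We now show that the procedure is optimal in all sufficiently large dimensions.

THEOREM 2. *For $d\ge16$,*
$$Q^{\rm cube}(\varepsilon)\gtrsim\varepsilon^{-2d/(d+7)}\qquad\text{and}\qquad Q^{\rm space}(\varepsilon)\gtrsim\varepsilon^{-2}.$$
*Both bounds hold for $C^\infty$ functions, even if a query returns derivatives of arbitrary order.*

REMARK. The idea is as follows. A valley of depth $T$ needs walls of width $w=\sqrt T$. We let the valley split repeatedly into about $w^2$ corridors, each following its own random walk for $b$ steps of length $w$. Finding the corridor that continues costs $\sqrt{w^2}\cdot b$ queries, which is the distance covered. A narrower valley of the same kind runs along the correct corridor and prevents stationary points. The construction occupies about $w^3$ cells of side $w$, and hiding it from $w^2$ quantum queries takes $w^7$ cells.

4.1. *The hard functions.* The notation of Section 3 is no longer in force. Put $m=d-1\ge15$ and write points as $(s,y)\in\mathbb R\times\mathbb R^m$. We refer to $s$ as time.

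Fix a smooth function $\eta$ that equals $0$ on $(-\infty,0]$, equals $1$ on $[1,\infty)$, and has $\eta'>0$ in between. Let $\phi_r(y)=1-\eta(|y|/r-1)$. Fix also a smooth convex function $\theta$ with $\theta=0$ on $(-\infty,1/2]$ and $\theta'=1$ on $[1,\infty)$.

*Scales.* Let $e_*$ be a large constant. Starting from a much larger integer $e$, iterate $e\mapsto\lceil e/\sqrt2\rceil$ until the value is at most $2e_*$. List the values as $e_0<\dots<e_L=e$, and put
$$w_\ell=2^{e_\ell},\qquad T_{\ell+1}=w_\ell^2,\qquad T=T_{L+1}.$$
Let $\lambda_\ell=2^\ell$ for $1\le\ell<L$ and $\lambda_L=1$, so that $\sum1/\lambda_\ell\le2$. For $1\le\ell\le L$, omitting the subscript $\ell$ where it is clear, set
$$b=\frac{T_\ell}{16\lambda^2w},\quad\nu=\lceil(\lambda^6w^2)^{1/m}\rceil,\quad\beta=\lceil b^{2/m}\rceil,\quad a=\lceil(\lambda^8w^6)^{1/m}\rceil,\quad R_\ell=20\sqrt m\,aw.$$
Also put $R_0=2w_0$.

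We have $T_\ell\asymp w_\ell^{\sqrt2}$ and $6/m<\sqrt2-1$. Moreover, $\log\lambda_\ell/\log w_\ell$ is uniformly small when $e_*$ is large. Hence
$$\nu(\beta+1)\le a\le b,\qquad2R_{\ell-1}\le w_\ell\le R_\ell\le T_\ell/8,\qquad w_\ell\le T_{\ell-1}\le\frac{T_\ell}{16\lambda_\ell},\tag{4}$$
the last for $\ell\ge2$. The definitions also give
$$\nu^{m/2}b\gtrsim\lambda_\ell T_\ell,\qquad(a/\nu)^{m/2}\gtrsim\lambda_\ell T_{\ell+1}.\tag{5}$$

*Configurations.* A *link* of level $\ell\in\{1,\dots,L\}$ is an interval $[kT_\ell,(k+1)T_\ell)\subset[0,T)$. Its *parent* is the link of level $\ell+1$ containing it, or $[0,T)$ if $\ell=L$. Each link carries the following data:

- an *entry* $u\in5w\{0,\dots,a-1\}^m$, which is fixed to be $0$ for the first link in a parent;
- a *winner* $\omega$ in the set of *lanes* $\{0,\dots,\nu-1\}^m$;
- for each lane $\alpha$, a sequence of $b$ increments in $\{0,1\}^m$.

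The *exit* $u'$ of a link is the entry of the next link of its level. The final link of level $\ell<L$ has exit $0$. The final link of level $L$ has a free exit $u_{\rm end}$, taken from the same set as the entries. A *configuration* $X$ is a choice of all the free data.

Let $\xi_\alpha(k)\in\{0,\dots,\beta\}^m$ be the coordinatewise distance to $2\beta\mathbb Z$ of the sum of the first $k$ increments of lane $\alpha$.

*Corridors.* On each link we define a route $\gamma_\ell(s)\in\mathbb R^m$ and a cutoff $\chi_\ell(s,y)$. The link begins with a *rest* of duration $T_\ell(1-1/(2\lambda))$, during which $\gamma_\ell=u$ and $\chi_\ell=\phi_w(y-u)$. Eight phases of duration $b\lambda w$ follow. Each change below is a linear interpolation with time profile $\eta$, and whatever is not mentioned stays fixed.

1. The radius of the cutoff grows from $w$ to $7\sqrt m\,\nu w$.
2. The route moves to $u+5w\omega$.
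3. The cutoff decreases pointwise to $\sum_\alpha\phi_w(y-u-5w\alpha)$. From now on the route is the center of bump $\omega$.
4. The center of each bump $\alpha$ moves to $u+5w(\beta+1)\alpha$.
5. In $b$ moves of equal duration, this center visits $u+5w((\beta+1)\alpha+\xi_\alpha(k))$ for $k=1,\dots,b$.
6. All bumps other than $\omega$ fade to zero.
7. The remaining bump moves to $u'$.
8. Nothing changes.

Different bumps have disjoint supports. In phases 5 and 6 they stay in disjoint regions, which are determined by $u$ and $\alpha$. The cutoff equals $1$ on the ball $B(\gamma_\ell(s),w_\ell)$ and is supported in $B(0,R_\ell)$. By (4), all centers and radii have speed $O(1/\lambda_\ell)$ and acceleration $O(1/w_\ell)$.

The first $w_\ell/2$ time units of a link are its *opening*. At time $t$ of the opening, put
$$\tilde\chi_\ell=\phi_r(y-u),\qquad r=w_{\ell-1}+(w_\ell-w_{\ell-1})\,\eta(2t/w_\ell).$$
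After the opening, put $\tilde\chi_\ell=\chi_\ell$.

*The function.* Set $\gamma_0=0$ and $y_\ell=y-\sum_{i\ge\ell}\gamma_i(s)$, so that $y_{L+1}=y$. Let $k_\ell(s)$ be the number of completed links of level $\ell$ in the current parent. For $0\le s<T$ define
$$E_0=3\big(T_1+(s\bmod T_1)\big)\phi_{w_0}(y_0),\qquad E_\ell=3T_\ell\,(k_\ell\chi_\ell+\tilde\chi_\ell)(s,y_{\ell+1}).$$
For $s<0$ put $E_0=3(T_1+s+\theta(-s-1))\phi_{w_0}(y)$, and $E_\ell(s,y)=E_\ell(0,y)$ for $\ell\ge1$. Finally, let
$$\Psi=\Big(1-\eta\Big(\frac{s-T+w_L}{w_L}\Big)\Big)\sum_{\ell=0}^LE_\ell,\qquad U=\theta(|y|-\theta(s)),$$
with $\Psi=0$ for $s\ge T$, and define
$$F_X=s+2\theta(-s)+U-\Psi.$$
Thus depth is created by $E_0$ and is handed outward, during the openings, to wider walls.

Put $Z_X=[T-w_L,T]\times\bar B(u_{\rm end},2w_L)$. These sets are disjoint for different values of $u_{\rm end}$.

LEMMA 4.1. *The function $F_X$ is $C^\infty$ and $|\nabla^2F_X|\lesssim1$. The function $\Psi$ vanishes for $|y|\ge2R_L$ and satisfies $0\le\Psi\lesssim T$, $|\nabla\Psi|\lesssim\sqrt T$ and $|\nabla^2\Psi|\lesssim1$. Outside $Z_X$, $|\nabla F_X|\gtrsim1$.*

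The next lemma coils the construction into a cube of comparable volume.

LEMMA 4.2. *There are a cube of side $\asymp T^{(d+7)/(2d)}$, a smooth embedding $\Phi$ that does not depend on $X$, and smooth functions $\tilde F_X$ with $|\nabla^2\tilde F_X|\lesssim1$, such that:*

(a) *$\tilde F_X-\tilde F_Y$ equals $(F_X-F_Y)\circ\Phi^{-1}$ on the image of $\Phi$ and vanishes elsewhere;*

(b) *at every point of the cube outside $\Phi(Z_X)$, the function $\tilde F_X$ decreases at rate $\gtrsim1$ in some feasible unit direction.*

4.2. *Proof of Theorem 2.* We use the spectral form of the adversary method [Ambainis (2002), Barnum, Saks and Szegedy (2003)].

Choose a link $J_L$ of level $L$ uniformly. For $\ell=L,\dots,2$, choose $J_{\ell-1}$ uniformly among the links of level $\ell-1$ lying in the rest of $J_\ell$. Put $J_{L+1}=[0,T)$. Since $\prod(1-1/(2\lambda_\ell))\gtrsim1$,
$$\Pr(s\in J_\ell)\lesssim T_\ell/T\qquad\text{for every }s.\tag{6}$$
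Choose also independent uniform indices $t_\ell\in\{0,\dots,b_\ell-1\}$.

Given these choices, transform a configuration $X$ into $Y$ as follows, at every level $\ell$. Draw a fresh uniform winner $\omega'$ for $J_\ell$. In the old and new winning lanes of $J_\ell$, resample the increments after the first $t_\ell$. Resample all free data of the later links of that level. Finally, resample $u_{\rm end}$.

For fixed choices, the transition matrix of this transformation is symmetric. Let $P$ be its average over the choices. For a point $z$, let $P_z$ retain only those entries $P(X,Y)$ for which $F_X$ and $F_Y$ differ at $z$ in value or in some derivative.

LEMMA 4.3. *For every $z$, the operator norm satisfies $\|P_z\|\lesssim1/T$.*

PROOF. Let $z=(s,y)$. We may assume that $0\le s<T$, since otherwise $P_z=0$. Fix the links $J_i$, and let $\ell$ be the least index with $s\in J_\ell$. If $\ell=1$, we bound the norm by $1$.

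Let $\ell\ge2$. At time $s$ all levels above $\ell$ are at rest at unchanged entries. Their terms, and the coordinate $y_{\ell+1}$ if $\ell\le L$, are therefore the same in $X$ and $Y$. If $s$ precedes $J_{\ell-1}$, the other terms agree too. Otherwise a difference arises in one of two ways, treated below.

Both cases use Schur's test. For fixed choices, the transition matrix restricted to a set $S$ of pairs $(X,Y)$ has norm at most
$$\big(\max_X\Pr(S\mid X)\cdot\max_Y\Pr(S\mid Y)\big)^{1/2}.\tag{7}$$

*Case 1: the cutoff $\chi_\ell$ differs at $(s,y_{\ell+1})$.* This requires $\ell\le L$ and one of the phases 5 to 8. By unimodality of the binomial law, a lane's position after $j\ge1$ fresh increments has atoms of size $O(q_j)$, where $q_j=j^{-m/2}+\beta^{-m}$. As $m>4$ and $\beta^m\ge b^2$,
$$\frac1b\sum_{j=1}^b\sqrt{q_j}\lesssim\frac1b.\tag{8}$$

Suppose that $s$ is in move $k$ of phase 5, or in phase 6, in which case put $k=b$. Only one lane $\alpha$ can reach $z$, and it is determined by data common to $X$ and $Y$. A difference requires that $t_\ell<k$, that $\alpha$ wins in one of the two configurations, and that its bump covers $z$ in one of them. This gives four sets of pairs.

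Given either configuration, $\alpha$ wins in the other with probability $\nu^{-m}$. If it wins in either, its tail is resampled, and the resampled bump covers $z$ with probability $O(q_{k-t_\ell})$. In each of the four cases, (7) is thus $O((\nu^{-m}q_{k-t_\ell})^{1/2})$.

In phases 7 and 8, the single bump must cover $z$ in one of the configurations. Its center is a convex combination of the winner's last position and the exit. Given the other configuration, these are independent points of $5w\mathbb Z^m$, with atoms $O(\nu^{-m}q_{b-t_\ell})$ and $a^{-m}$ respectively. One of the two coefficients is at least $1/2$. The probability of covering $z$ is therefore $O(\nu^{-m}q_{b-t_\ell}+a^{-m})$.

Averaging over $t_\ell$ and using (8) and (5), Case 1 contributes
$$O(\nu^{-m/2}/b+a^{-m/2})=O(1/(\lambda_\ell T_\ell)).$$

*Case 2: a term $E_i$ with $i<\ell$, or one of its derivatives, is nonzero at $z$ in one of the configurations.* By (4), $y_\ell$ then lies in the support of $\chi_{\ell-1}(s,\cdot)$. Let $J'$ be the link of level $\ell-1$ containing $s$.

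If $\ell\le L$ and $J'$ is the last link in $J_\ell$, then $s$ is in phase 8 of $J_\ell$ and the bump of level $\ell$ covers $z$. That event has just been bounded.

Otherwise both the entry and the exit of $J'$ are fresh and uniform. Before phase 7 of $J'$, the support is a translate, by the entry, of a set covered by $O(\nu_{\ell-1}^m)$ balls of radius $w_{\ell-1}$. In phases 7 and 8 the convex combination argument applies. In either situation the conditional probability is $O((\nu_{\ell-1}/a_{\ell-1})^m)$. By (7) and (5), this contributes $O(1/(\lambda_{\ell-1}T_\ell))$.

Averaging over the links by (6), we conclude that
$$\|P_z\|\lesssim\frac{T_1}T+\sum_{\ell=2}^{L}\frac{T_\ell}T\,\frac1{\lambda_\ell T_\ell}+\sum_{\ell=2}^{L+1}\frac{T_\ell}T\,\frac1{\lambda_{\ell-1}T_\ell}\lesssim\frac1T.\qquad\square$$

Consider an algorithm that, for every $X$, outputs a point of $Z_X$ with probability at least $2/3$. Let $\psi_X^k$ be its state after $k$ queries, and let $\psi_{X,z}^k$ be the component querying $z$. Put $S_k=\mathbb E\langle\psi_X^k,\psi_Y^k\rangle$, where $X$ is uniform and $Y\sim P(X,\cdot)$. Then $S_0=1$, and
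$$|S_{k+1}-S_k|\le2\sum_z\|P_z\|\,\mathbb E\|\psi_{X,z}^k\|^2\lesssim1/T.$$
With probability $1-a_L^{-m}$ the sets $Z_X$ and $Z_Y$ are disjoint, and then the final states have overlap at most $2\sqrt2/3$. The algorithm therefore makes $\Omega(T)$ queries. By Lemma 4.2(a), the same holds for finding a point of $\Phi(Z_X)$ with queries to $\tilde F_X$.

It remains to rescale. For a large constant $C$, the function $f(x)=F_X(\sqrt T\,x)/(CT)$ is admissible on $\mathbb R^d$. By Lemma 4.1, its $\varepsilon$-stationary points correspond to points of $Z_X$ when $\varepsilon\le cT^{-1/2}$.

Likewise, map the cube of Lemma 4.2 onto $[0,1]^d$ and divide $\tilde F_X$ by $C$ times the squared side length. The $\varepsilon$-stationary points then correspond to points of $\Phi(Z_X)$ when $\varepsilon\le cT^{-(d+7)/(2d)}$. In each case, take the largest permitted $T=4^e$. □

**5. Concluding remarks.** For $d\ge16$, the optimal exponents on the cube are now known in all three query models. They are $2(d-1)/(d+1)$ for deterministic algorithms and $2d/(d+4)$ for randomized algorithms [Ou, Paudice and Wang (2026)], and $2d/(d+7)$ for quantum algorithms. On $\mathbb R^d$ all three exponents equal $2$.

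The restriction $d\ge16$ comes from the inequality $6/(d-1)<\sqrt2-1$, which lets each level fit inside the next. We do not claim that it is necessary. For $2\le d\le15$ we have proved a quantum speedup on the cube, but no matching lower bound. It also remains to determine whether the logarithmic factors in Theorem 1 can be removed.

## APPENDIX

PROOF OF LEMMA 3.1. As in Krovi et al. (2016) and Apers, Gilyén and Jeffery (2021), we slow the walk on $A$. For $q\ge1$, define
$$\pi(x)=W,\qquad\pi(v)=q\deg v\ \text{ on }A,\qquad\pi(v)=\deg v\ \text{ elsewhere}.$$
Let $M$ be the reversible chain with $M(v,v')=c(v,v')/\pi(v)$ for $v'\ne v$. Put $\tau=4Wr$ and
$$u_q=(I+\tau(I-M))^{-1}\mathbf 1_x.$$
Then $0\le u_q\le1$, and $u_q$ attains the minimum
$$\Theta(q)=\min_u\big\{\|u-\mathbf 1_x\|_\pi^2+\tau\mathcal E(u)\big\}.$$

We first describe one *trial*, which is a form of quantum fast-forwarding [Apers and Sarlette (2019)]. Let $D=\pi^{1/2}M\pi^{-1/2}$. A row of $M$ can be prepared coherently with $O(1)$ queries. Hence $k$ steps of the walk of Szegedy (2004) implement the Chebyshev polynomial $\mathsf T_k(D)$ as a block of a unitary, using $O(k)$ queries. Any convex combination of $\mathsf T_0(D),\dots,\mathsf T_k(D)$ can be implemented as a block at the same cost [Childs, Kothari and Somma (2017)].

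Choose $\varrho\in(0,1)$ with $\tau=2\varrho/(1-\varrho)^2$. The Poisson kernel identity
$$\frac1{1+\tau(1-z)}=\frac{1-\varrho}{1+\varrho}\Big(1+2\sum_{k\ge1}\varrho^k\,\mathsf T_k(z)\Big),\qquad|z|\le1,$$
is a convex combination, and $1-\varrho\asymp\tau^{-1/2}$. Truncate it at $k=O(\sqrt\tau\log n)$, apply it to $|x\rangle$, and measure the block flag and the vertex. Up to total error $n^{-2}$, the trial yields $v$ with probability $\pi(v)u_q(v)^2/W$, and otherwise yields nothing.

The routine performs $O(\log n)$ trials for each power of two $q<4W$. It returns the first vertex of $A$ that it sees.

For (a), the test function $u\equiv1$ gives $\Theta(1)\le W/8$. If $R(x,A)\le r$ and $q\ge4W$, then $\Theta(q)\ge W/4$. Indeed, either $u(x)\le1/2$, or $u\ge1/4$ somewhere on $A$, or $\mathcal E(u)\ge1/(16r)$, and each alternative costs at least $W/4$. Testing $\Theta(2q)$ with $u_q$ gives
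$$\Theta(2q)-\Theta(q)\le\sum_{v\in A}\pi(v)u_q(v)^2.$$
Summing over $q$, the ideal success probabilities add up to at least $1/8$. Repetition proves (a).

For (b), we may restrict to the component of $x$, since $u_q$ vanishes elsewhere. Let $\psi$ equal $0$ at $x$ and $1$ on $B$, and be harmonic at all other vertices. Its net outflow is nonnegative on $B$ and equals $-1/R(x,B)$ at $x$. The equation for $u_q$ gives
$$\sum_{v\in B}\pi(v)u_q(v)^2\le\langle u_q,\psi\rangle_\pi=-\tau\mathcal E(u_q,\psi)\le\tau/R(x,B).$$
An ideal trial thus lands in $B$ with probability at most $4r/R(x,B)$. A union bound over the $O(\log^2n)$ trials proves (b). □

PROOF OF LEMMA 4.1. *Smoothness.* Smoothness at $s=0$ and at $s=T$ is immediate from the definitions. Suppose that $s\in(0,T)$ is a multiple of $T_j$ but not of $T_{j+1}$. Then $y_0=\dots=y_j$ at this time. Both one-sided limits of $E_0+\dots+E_j$ equal
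$$3\Big(T_1\phi_{w_0}+\sum_{i<j}T_{i+1}\phi_{w_i}+k_j(s)T_j\phi_{w_j}\Big)(y_j).$$
At fixed $y_j$, the first time derivative is $3\phi_{w_0}(y_j)$ on both sides, and the higher ones vanish, because $\eta$ is flat at its endpoints. The remaining terms are smooth across this time. Hence $F_X$ is smooth.

*Interaction of the terms.* Let $0\le s<T$. Call a term *active* at a point if one of its derivatives of positive order is nonzero there, taking time derivatives from the right. If $E_i$ is nonzero or active, (4) gives
$$|y_j|\le R_i+\dots+R_{j-1}\le2R_{j-1}\qquad\text{for all }j>i,\tag{9}$$
and $2R_{j-1}\le w_j$ for $j\le L$. In particular, $\Psi$ has the stated support.

For $j\ge1$, the term $E_j$ is inactive where $|y_j|\le w_{j-1}$. After its opening, it is inactive where $|y_j|\le w_j$. Consequently, if $E_i$ and $E_j$ are both active and $i<j$, then level $j$ is in an opening. By (4), either $j=1$ or level $j-1$ is in the first rest of its parent, so $y_{j-1}=y_j$. Then (9) rules out $i<j-1$. Thus at most two of the $E_\ell$ are active. If two are, they are radial about the same center.

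The same conclusion about centers holds for $U$. Let $j$ be the highest level whose first rest in $[0,T)$ has ended, with $j=0$ if there is none. If $j\ge1$ and some $E_i$ with $i\le j$ is active, then
$$|y|=|y_{j+1}|\le2R_j\le T_j/2-1\le\theta(s),$$
so $U$ is inactive. Any term that is active together with $U$ is therefore $E_0$ or a resting term, and is radial about $0$.

*Bounds.* The sum $\sum_{i\ge\ell}\gamma_i$ has speed $O(1)$ and acceleration $O(1/w_\ell)$. Each cutoff in $E_\ell$ has a coefficient $O(r^2)$, first derivatives $O(1/r)$ and second derivatives $O(1/r^2)$. Here $r=w_{\ell-1}$ for $\tilde\chi_\ell$ and $r=w_\ell$ otherwise. Since at most two terms are active, $\sum E_\ell$ satisfies the bounds claimed for $\Psi$. They persist for $s<0$, and also after multiplication by the final factor, which varies on the scale $w_L=\sqrt T$. The other summands of $F_X$ have bounded Hessians.

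*The gradient.* Let $s<0$. If $|y|\ge1$, the radial derivative of $F_X$ is at least $1$. If $|y|\le1$, then
$$\partial_sF_X=1-2\theta'(-s)-3(1-\theta'(-s-1))\le-1.$$

Now let $s\ge0$. For $s\ge T-w_L$, the function $\Psi$ vanishes near every point outside $Z_X$, and only $U$ can be active. Thus the final factor in $\Psi$ plays no role, and two cases remain.

In the first case, the only active term is one $E_\ell$, $\ell\ge1$, whose rest has ended. Then $\chi_\ell$ is nonincreasing along some direction $(1,v)$ with $|v|\lesssim1$. In phase 1, take the outward velocity of the level sets. In phases 4, 5 and 7, take the velocity of the bump concerned. Otherwise take $v=0$. After adding the velocity of $\sum_{i>\ell}\gamma_i$ to $v$, the derivative of $F_X$ in this direction is at least $1$.

In the second case, all active terms among $E_0,\dots,E_L$ and $-U$ are nonincreasing radial functions about one center, which moves with speed $O(1)$. Let $\partial_r$ be the radial derivative, and let $\hat\partial_s$ be the time derivative in the frame of this center. Every such term $E$ other than $E_0$ expands at bounded speed, so $0\le\hat\partial_sE\lesssim-\partial_rE$. Hence
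$$\hat\partial_sF_X=1-3\phi_{w_0}(y_0)-S,\qquad S\ge0,\qquad\partial_rF_X\gtrsim S+|\nabla\phi_{w_0}(y_0)|.$$
If $\partial_rF_X$ is below a small constant, then $S\le1/4$ and $\phi_{w_0}(y_0)\notin[1/6,1/2]$. It follows that $|\hat\partial_sF_X|\ge1/4$. □

PROOF OF LEMMA 4.2. Put $\rho=2R_L$ and $n=(T\rho^m)^{1/d}$. Since $\lambda_L=1$, we have $\rho^m\asymp w_L^{m+6}$. Therefore
$$n\asymp T^{(d+7)/(2d)},\qquad\sqrt T\le\rho\le n\le T.$$
Let $N=2\lceil n/\rho\rceil$ and $G=N^m$. Then $G\asymp T/n\le\rho$.

*The embedding.* As $N$ is even, the grid $\{0,\dots,N-1\}^m$ has a Hamiltonian cycle. Extend it periodically to a sequence $(v_k)$ with $v_0=0$. Let $K$ be a large constant, and let $s_1$ be a large constant multiple of $Kn$. Form the polygon consisting of the ray $\{(s,0):s\le s_1\}$, followed by the vertices
$$(s_1+kK\rho/G,\ K\rho\,v_k),\qquad k\ge0.$$
Consecutive edge directions have nonnegative inner product. Nonconsecutive edges are at least $K\rho/2$ apart, since either their projections to $\mathbb R^m$ are disjoint in the grid or their heights differ by at least $K\rho(G-2)/G$.

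Mollify the polygon at scale $K\rho/100$ and parametrize it by arc length, keeping $c(s)=(s,0)$ on the straight part. With constants independent of $K$, the resulting curve satisfies
$$|c''|\lesssim(K\rho)^{-1},\qquad|c'''|\lesssim(K\rho)^{-2},\qquad|c(s)-c(s')|\gtrsim\min\{|s-s'|,K\rho\}.$$
Its first coordinate increases at rate $\gtrsim1/G$.

Transport the standard normal frame along the curve by $\mathbf n_i'=-\langle c'',\mathbf n_i\rangle c'$, and set
$$\Phi(s,y)=c(s)+\sum_iy^{(i)}\mathbf n_i(s),\qquad s<T+2\rho,\quad|y|<3\rho.$$
For large $K$, the preceding bounds make $\Phi$ an embedding. Both $\Phi$ and its inverse have first derivatives $O(1)$ and second derivatives $O(1/\rho)$. Moreover, $\partial_s\Phi$ is a multiple of $c'$ by a factor at least $1/2$. The first coordinate $\Phi_0$ therefore satisfies $\partial_s\Phi_0\gtrsim1/G$.

Since $T/G\asymp n$, the image of $\{s\ge0\}$ lies in the interior of a centered cube of side $O(n)$. This is our cube. By the choice of $s_1$, both $U$ and $U\circ\Phi$ vanish on the part of the tube where $s\ge5n$.

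*The functions.* Take a smooth convex function $B$ with $B=0$ on $(-\infty,5n]$, $B'=C_2G$ on $[6n,\infty)$ and $B''\lesssim G/n\lesssim1$. Put
$$F^0=s+2\theta(-s)+U+B(s),\qquad\Delta=\Phi_0+B(\Phi_0)-s.$$
For a large constant $C_2$, the function $\Delta$ vanishes for $s\le5n$ and is nondecreasing in $s$. It satisfies $0\le\Delta\lesssim\rho^2$, $|\nabla\Delta|\lesssim\rho$ and $|\nabla^2\Delta|\lesssim1$.

With $\zeta=\phi_\rho(y)(1-\eta((s-T)/\rho))$, define
$$\tilde F_X=F^0-(\Psi+\zeta\Delta)\circ\Phi^{-1},$$
extending the last term by zero. The Hessian bound follows from these estimates and Lemma 4.1. Part (a) is immediate.

For (b), note that on the tube
$$\tilde F_X\circ\Phi=F_X+(1-\zeta)\Delta.$$
Where $s\le5n$ or $\zeta=1$, its gradient is $\nabla F_X$, and Lemma 4.1 applies. On the remainder of the tube, $\Psi$ and $U$ vanish, and its time derivative is
$$1+(1-\zeta)\partial_s\Delta-\Delta\,\partial_s\zeta\ge1.$$

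Off the tube, $\tilde F_X=F^0$. For $s\ge0$ this decreases at rate at least $1$ along $-(1,y/|y|)$, with $y/|y|$ read as $0$ on the axis. For $s<0$ we have $\tilde F_X=F_X$, which decreases at rate at least $1$ either toward the axis or in the direction of increasing $s$. These last two cases include all boundary points of the cube, and the stated directions are feasible there. □
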